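\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sR}{\mathsf R}
\newcommand{\dd}{\mathrm d}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title{On limit cycles and chaos in the Polchinski flow\\ of Euclidean field theories}
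\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the renormalisation group flow of a Euclidean field theory can end on a limit cycle or on a chaotic attractor, a possibility raised by Wilson in the 1970s. More precisely, in every dimension, every flow on a closed manifold is, up to an arbitrarily small $C^1$ perturbation and a constant change of time, the action of dilations on a family of continuum theories. The construction is non-perturbative. The theories have finitely many Grassmann fields and a homogeneous long-range covariance with real exponents; reflection positivity is not required. The proof rests on the correspondence between the Polchinski flow and the extraction of divergent diagrams. We prescribe the divergences by a combinatorial construction, and we use the flow to turn them into an exact beta function.
\end{abstract}

\tableofcontents

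\section{Introduction}

The purpose of this paper is to determine which dynamical systems can occur as renormalisation group flows. In nearly all applications the flow ends on a fixed point, and the resulting quantum field theory is scale invariant. Wilson observed that the formalism does not force this. He discussed limit cycles in \cite{Wil71}, and the possibility of ergodic or turbulent behaviour is raised in \cite{WK74}; see also \cite{MN03}. A theory on a limit cycle would be invariant under a discrete group of dilations only, while a theory on a chaotic attractor could look different at every scale. To our knowledge, no Euclidean invariant interacting field theory with either behaviour has been constructed. We construct both, in the class of long-range fermionic theories.

Let us describe this class. Fix $d\geq1$. A \emph{model} consists of a finite set $I$, a real antisymmetric matrix $(M_{ab})_{a,b\in I}$, and numbers $\Delta^0_a\in(0,d/2)$ and $e_a\in\R$. For small $\eps>0$ we set $\Delta_a=\Delta_a^0-\eps e_a$, and we consider scalar Grassmann fields $\psi_a$ on $\R^d$ with the formal weight
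\begin{equation}\label{eq:model}
 e^{V(\psi)}\,\dd\mu_P(\psi),\qquad P_{ab}(x)=M_{ab}\,|x|^{-\Delta_a-\Delta_b}.
\end{equation}
Here $\mu_P$ is the Gaussian integration with covariance $P$. It is Euclidean invariant and exactly scale invariant, so that any periodicity in the scale has to come from the interaction $V$. When $P$ is invertible, the kinetic term is a matrix of fractional Laplacians. The case of equal dimensions $\Delta_a$ close to $d/4$ is the long-range symplectic fermion model of \cite{GMR21}.

A \emph{local monomial} is a product of an even, positive number of fields and derivatives of fields at one point. Its dimension is the sum of the $\Delta_a^0$ of its fields and of its number of derivatives. It is relevant, marginal or irrelevant if this dimension is smaller than, equal to or larger than $d$. We call the model \emph{admissible} if no marginal monomial contains a derivative, and we write $E$ for the real span of the marginal monomials.

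There are two ways to renormalise \eqref{eq:model}. The Polchinski flow \cite{P84} integrates the field scale by scale. It gives maps $R^s$, which integrate the lengths between $1$ and $e^s$ and then rescale. The Connes--Kreimer approach \cite{CK00} extracts the divergent parts of Feynman diagrams and contracts them to points. At lowest order it gives the vector field
\begin{equation}\label{eq:beta0}
 \beta_0(g)=eg+\tfrac12|S^{d-1}|\,\fp(g\star g),\qquad g\in E .
\end{equation}
In this formula $e$ multiplies a monomial by the sum of the $e_a$ of its fields, and $\fp$ is the projection on $E$. The product $F\star F'$ is the sum, with the signs of Wick's rule, over all ways of contracting some fields of $F$ with some fields of $F'$, a contraction of $\psi_a$ with $\psi_b$ having the value $M_{ab}$.

Bruned, Laubie and Minguella \cite{BLM26} showed that the two approaches agree. Their key observation is that the derivative in the scale marks one edge of a diagram, and that cutting this edge is dual to the two operations of the Polchinski equation. We use this idea in order to design a flow. On the diagrammatic side, \eqref{eq:beta0} is a finite combinatorial object that we can prescribe. On the side of the flow, the fermionic expansion converges, and this allows us to control everything that \eqref{eq:beta0} leaves out.

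\subsection{Main results}

The space of interactions, the maps $R^s$ for $s$ larger than a constant $\tau$, and the Schwinger functions are defined in Sections \ref{sec:setting} and \ref{sec:beta}. The Schwinger functions are in infinite volume, with both cut-offs removed. For a family $G=(G_{a_1\dots a_k})_{k\geq1}$ of distributions, we write
\[
 (\mathcal D_sG)_{a_1\dots a_k}(y_1,\dots,y_k)=e^{s(\Delta_{a_1}+\dots+\Delta_{a_k})}\,G_{a_1\dots a_k}(e^sy_1,\dots,e^sy_k).
\]

\begin{theorem}\label{thm:main}
Let $d\geq1$, let $f$ be a $C^1$ vector field on a closed smooth manifold $\Sigma$, and let $\cU$ be a $C^1$ neighbourhood of $f$. There is an admissible model with invertible covariance such that, for all small $\eps>0$, there are a vector field $f_\eps\in\cU$, with flow $\varphi$, and interactions $(V^x)_{x\in\Sigma}$ with the following properties.
\begin{enumerate}
\item[(i)] $R^sV^x=V^{\varphi_{\eps s}(x)}$ for all $x\in\Sigma$ and $s\geq\tau$.
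\item[(ii)] The trajectory through $V^x$ defines Euclidean invariant, tempered Schwinger functions $G^x$. The map $x\mapsto G^x$ is continuous and injective, and
\[
 \mathcal D_sG^x=G^{\varphi_{\eps s}(x)}\qquad\text{for all }s\in\R .
\]
\item[(iii)] There is a non-empty open set $\cO\subset E$, independent of $\eps$, with the following property. For every $g\in\cO$ there is a linear combination $r$ of relevant monomials such that the iterates under $R^\tau$ of the local interaction $\eps\int\wick{g+r}\,\dd y$ converge to the set $\{V^x:x\in\Sigma\}$.
\end{enumerate}
\end{theorem}

Property (iii) says that, once the relevant couplings are tuned to criticality, no further tuning is needed to reach $\Sigma$. Two choices of $f$ give the behaviours envisaged by Wilson.

\begin{corollary}\label{cor:main}
In every dimension $d\geq1$, each of the following occurs on an attractor in the sense of (iii).
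\begin{enumerate}
\item[(a)] \emph{A limit cycle.} There is $T>0$ such that $\mathcal D_sG^x=G^x$ if and only if $s\in T\mathbf Z$. Moreover, there is no continuous family of matrices $\Lambda_s$, with $\Lambda_0=1$, such that $\mathcal D_sG^x$ is obtained from $G^x$ by the change of fields $\psi\mapsto\Lambda_s\psi$ for all $s$.
\item[(b)] \emph{Chaos.} Dilations act on the theories $G^x$ as a transitive Anosov flow. In particular this action has positive topological entropy, a dense orbit, and a dense set of periodic orbits.
\end{enumerate}
\end{corollary}

The second sentence of (a) rules out the cycles that are only rotations in the space of fields. The analytic part of the proof is the following statement, which holds for every admissible model. We write $B_\rho$ for the closed ball of radius $\rho$ in $E$.

\begin{theorem}\label{thm:beta}
Fix an admissible model and $\rho>0$. For small $\eps>0$ there are interactions $(V_g)_{g\in B_\rho}$ and a vector field $\beta_\eps$ on $B_\rho$, with $\|\beta_\eps-\beta_0\|_{C^1}=O(\eps)$, such that every solution $g\colon\R\to B_\rho$ of $\dot g=\eps\beta_\eps(g)$ satisfies
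\[
 R^sV_{g(t)}=V_{g(t+s)},\qquad t\in\R,\ s\geq\tau .
\]
Every such solution defines Euclidean invariant Schwinger functions with $\mathcal D_sG^{g(0)}=G^{g(s)}$.
\end{theorem}

\begin{remark}
The number of fields and the degree of the interaction depend on $f$ and $\cU$. The kinetic term is not local, and the covariance pairs fields of different dimensions, so the free theory is not conformal. We make no claim about local reflection positive theories, for which monotonicity results such as \cite{Zam86,LPR13} are an obstruction.
\end{remark}

\subsection{Literature}

Limit cycles are well understood in non-relativistic quantum mechanics \cite{GW02}. Periodic and chaotic renormalisation maps are known on hierarchical lattices \cite{MBK82,DEE83}, and uncomputable ones for specially designed spin Hamiltonians \cite{WOC22}. None of these systems is a Euclidean invariant field theory.

In field theory, the closest results are perturbative. Jepsen, Klebanov and Popov \cite{JKP21} found limit cycles, and Bosschaert, Jepsen and Popov \cite{BJP22} gave evidence for chaos. Both works use truncated beta functions, continued to a non-integer number of fields. The cyclic Kosterlitz--Thouless flows of \cite{LRS03}, recently revisited in \cite{Pas26}, pass through infinite coupling. The perturbative cycles of four-dimensional unitary theories turned out to be rotations of the fields \cite{FGS13,LPR13}.

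On the rigorous side, non-Gaussian fixed points of long-range fermions were constructed by Gaw\k{e}dzki and Kupiainen \cite{GK85} and by Giuliani, Mastropietro and Rychkov \cite{GMR21}. Their scaling operators are studied in \cite{GMRS24}. The estimates of Lemmas \ref{lem:tree} and \ref{lem:split} are versions of theirs for several fields, and we claim no novelty for them. The Wick ordered form of the flow goes back to \cite{Wie88}. The theorem of \cite{BLM26} concerns formal series for bosons, so we prove the fermionic identity that we need in Lemma \ref{lem:flow}.

The form of Theorem \ref{thm:main} is inspired by the universality results of Tao \cite{Tao18} and Torres de Lizaur \cite{TdL22} for the Euler equations. The approximation by ridge functions in Section \ref{sec:approx} is classical \cite{Pin99}. The new ingredients are the realisation of a universal family of quadratic vector fields by divergent diagrams (Section \ref{sec:univ}), and the passage from a discrete renormalisation map to an exact differential equation (Proposition \ref{prop:manifold}).

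\section{Setting}\label{sec:setting}

In this section and the next, an admissible model is fixed and $\eps$ is small. Constants may depend on the model, and on $\tau$ and $\rho$ once these are chosen, but never on $\eps$.

\subsection{Covariances and functionals}

We decompose $P=P^{[0,\infty]}$ by setting
\[
 P^{[\ell,\ell']}_{ab}(x)=\frac{2M_{ab}}{\Gamma(\frac{\Delta_a+\Delta_b}2)}\int_\ell^{\ell'}t^{-\Delta_a-\Delta_b}e^{-|x|^2/t^2}\,\frac{\dd t}t .
\]
We write $P_+=P^{[1,\infty]}$, $C_s=P^{[1,e^s]}$ and $\dot C_s=\partial_sC_s$. The function $e^{-|x-y|^2/t^2}$ is the $L^2$ product of two normalised Gaussians centred at $x$ and $y$. Hence there is a constant $\kappa$ such that, for $1\leq\ell\leq\ell'\leq\infty$ and $|\alpha|,|\alpha'|\leq d+1$,
\[
 \partial_x^\alpha\partial_y^{\alpha'}P_{ab}^{[\ell,\ell']}(x-y)=\langle \mathsf v_{a,\alpha,x},\mathsf w_{b,\alpha',y}\rangle,\qquad\|\mathsf v\|,\|\mathsf w\|\leq\kappa,
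\]
in a suitable Hilbert space. By Gram's inequality and $\Pf^2=\det$, a Pfaffian of such entries on $k$ legs is at most $\kappa^k$ in absolute value.

\begin{definition}
An \emph{observable} of degree $m$ is an expression
\[
 F_m=\sum_{a,\alpha}\int\mu_{a,\alpha}(\dd x_1\cdots\dd x_m)\,\partial^{\alpha_1}\psi_{a_1}(x_1)\cdots\partial^{\alpha_m}\psi_{a_m}(x_m),\qquad|\alpha_i|\leq d+1,
\]
where the $\mu_{a,\alpha}$ are measures. Two expressions are identified if they define the same antisymmetric form on Schwartz functions. For $F=\sum_{m\geq0}F_m$ we set
\[
 \|F\|_h=\sum_mh^m\inf\sum_{a,\alpha}\int\big(1+\max_i|x_i|\big)^{d+1}\,|\mu_{a,\alpha}|(\dd x),
\]
the infimum being over the expressions of $F_m$. This defines a Banach algebra $\cA_h$.

An \emph{interaction} is a family of forms $V=\int\mathsf t_yF\,\dd y$, where $\mathsf t_y$ is the translation by $y$ and $F$ is even with no constant term. We set $\|V\|_h=\inf\|F\|_h$, and we write $\cB_h$ for the Banach space of real, $O(d)$-invariant interactions. We complexify it when we use Cauchy estimates. A local polynomial is identified with its integral, so that $E\subset\cB_h$.
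\end{definition}

For a covariance $C$, let $\E_CF$ be the sum over all ways of contracting pairs of legs of $F$ with $C$. Constants are dropped when $\E_C$ acts on an interaction. We have $\E_C\E_{C'}=\E_{C+C'}$, and the Pfaffian bound gives $\|\E_{\pm P_+}F\|_h\leq\|F\|_{h+\kappa}$. Wick ordering is $\wick U=\E_{-P_+}U$. The truncated expectation $\E_C^T(F_1;\dots;F_n)$ is the sum over the connected diagrams with vertices $F_1,\dots,F_n$ and edges $C$.

The rescaling is $(S^sF)(\psi)=F(\psi^s)$, where $\psi^s_a(x)=e^{-s\Delta_a}\psi_a(e^{-s}x)$. If $\psi$ has covariance $P^{[\ell,\ell']}$, then $\psi^s$ has covariance $P^{[e^s\ell,e^s\ell']}$. On interactions, $S^s\int\mathsf t_yF\,\dd y=e^{ds}\int\mathsf t_yS^sF\,\dd y$.

\subsection{Diagrams and the renormalisation map}

Set $h_0=\kappa+2$, $h_1=2\kappa+3$ and $\Delta_*=\frac12\min_a\Delta^0_a$. We take $\tau$ so large that $4h_1e^{-\tau\Delta_*}\leq1$. A second lower bound on $\tau$ is imposed in Lemma \ref{lem:split}.

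\begin{lemma}\label{lem:tree}
There is $K$ such that, for $s\in[\tau,3\tau]$, $F\in\cA_{h_0}$ and $V_2,\dots,V_n\in\cB_{h_0}$,
\[
 \big\|S^s\E^T_{C_s}(F;V_2;\dots;V_n)\big\|_{4h_1}\leq n!\,K^{n-1}\|F\|_{h_0}\prod_{i=2}^n\|V_i\|_{h_0}.
\]
\end{lemma}

\begin{proof}
We use the fermionic tree formula \cite{AR98}, \cite[App.~D]{GMR21}. It writes the truncated expectation of $n$ monomials as a sum over the trees $\mathcal T$ on $\{1,\dots,n\}$, over the choices of a leg at each end of each edge of $\mathcal T$, and over the set of legs that stay external. The coefficient of the external legs is
\[
 \pm\prod_{\{p,q\}\in\mathcal T}C_{pq}\int\Pf\big(\sigma_{i(p)i(q)}C_{pq}\big)\,\dd\mu_{\mathcal T}(\sigma).
\]
The Pfaffian is over the remaining legs, $i(p)$ is the vertex of the leg $p$, and $\mu_{\mathcal T}$ is a probability measure on positive semi-definite matrices with unit diagonal.

Tensoring the Gram vectors of $C_s$ with those of $\sigma$, we see that each leg in the Pfaffian costs at most $\kappa$. After rescaling, each external leg costs at most $4h_1e^{-\tau\Delta_*}\leq1$. A vertex of degree $m$ with $j$ tree edges therefore costs at most $\frac{m!}{(m-j)!}(\kappa+1)^{m-j}\leq j!\,h_0^m$.

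Write $V_i=\int\mathsf t_{y_i}F_i\,\dd y_i$. The spatial weight of the result is at most the product of the weight of $F$, of $2^{d+1}$ times the weight of each $F_i$, and of $(1+|x|)^{d+1}$ for each tree edge with displacement $x$. We integrate over the $y_i$, starting from the leaves. Each edge then gives a weighted $L^1$ norm of a derivative of $C_s$, which is bounded in terms of $\tau$. Finally, Cayley's formula gives $\sum_{\mathcal T}\prod_ij_i!\leq16^nn!$, where the $j_i$ are the degrees in $\mathcal T$.
\end{proof}

\begin{definition}
For small $V\in\cB_{h_0}$, $F\in\cA_{h_0}$ and $s\in[\tau,3\tau]$, we set
\[
 R^sV=\sum_{n\geq1}\frac1{n!}S^s\E^T_{C_s}(\underbrace{V;\dots;V}_n),\qquad
 T^s_VF=\sum_{n\geq0}\frac1{n!}S^s\E^T_{C_s}(F;\underbrace{V;\dots;V}_n).
\]
For larger $s$ these maps are defined by composition.
\end{definition}

By Lemma \ref{lem:tree}, both series are analytic in $V$ on a ball independent of $\eps$.

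\begin{remark}\label{rem:formal}
Identities between these maps can be checked on formal series. Indeed, by analyticity and density it is enough to check them order by order, for $V$ of bounded degree. Each order is then a finite sum of absolutely convergent connected diagrams. If the integral defining $V$ is restricted to a ball, the two series are the expansions of $S^s\log\E_{C_s}e^V$ and of $S^s\big(\E_{C_s}[Fe^V]/\E_{C_s}e^V\big)$. The restriction is removed in each diagram by dominated convergence. In particular, for $s,s'\geq\tau$ with $s+s'\leq3\tau$,
\begin{equation}\label{eq:semigroup}
 R^{s'}R^s=R^{s+s'},\qquad T^{s'}_{R^sV}T^s_V=T_V^{s+s'}.
\end{equation}
\end{remark}

We use the coordinate $U\in\cB:=\cB_{h_1}$, with $V=\wick U\in\cB_{h_0+1}$, and we set $\hat R^sU=\E_{P_+}R^s\wick U$. Since $\E_{P_+}S^s=S^s\E_{P^{[e^s,\infty]}}$, the linear part of $\hat R^s$ is $S^s$. Lemma \ref{lem:tree} thus gives
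\begin{equation}\label{eq:Rhat}
 \hat R^sU=S^sU+\mathcal N^s(U),\qquad\|\mathcal N^s(U)\|_{h_1}\leq C\|U\|_{h_1}^2,
\end{equation}
with $\mathcal N^s$ analytic on a ball of $\cB$ independent of $\eps$.

\subsection{Extraction of the local parts}

\begin{lemma}\label{lem:split}
There is a splitting $\cB=E\oplus\cB_\rel\oplus\cB_\irr$, independent of $\eps$ and preserved by $S^s$, in which $\cB_\rel$ consists of combinations of relevant monomials. On $E$ we have $S^s=e^{\eps se}$. If $\tau$ is large, then $A=S^\tau$ satisfies
\[
 \|A|_{\cB_\irr}\|\leq\tfrac14,\qquad\|(A|_{\cB_\rel})^{-1}\|\leq\tfrac14 .
\]
\end{lemma}

\begin{proof}
Fix $m_0$ with $m_0\Delta_*\geq d+1$. Let $\pi$ vanish in degrees $m>m_0$. In degrees $m\leq m_0$, let $\pi$ expand all the fields at the origin and keep the terms with at most $d$ derivatives in total. On an interaction, this takes a Taylor polynomial of the kernel in Fourier space. So $\pi$ is a well-defined bounded projection on $\cB$, and it commutes with $S^s$. We claim that, on observables,
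\[
 \|S^s(1-\pi)F\|_{h_1}\leq Ce^{-(d+1)s}\|F\|_{h_1},
\]
with $C$ independent of $s\geq0$.

This is clear if $m>m_0$, and for the terms with more than $d$ derivatives. Consider a term with $k\leq d$ derivatives, and let $\varrho=\max_i|x_i|$. If $\varrho\leq e^s$, the Taylor remainder has $d+1$ derivatives and coefficients $O(\varrho^{d+1-k})$, and its weight after rescaling is at most $2^{d+1}$. If $\varrho>e^s$, we bound the term and its Taylor polynomial separately. After rescaling, each is $O((e^{-s}\varrho)^{d+1})$. This proves the claim.

On interactions we lose a factor $e^{ds}$, so that $\|S^s(1-\pi)\|\leq Ce^{-s}$. The range of $\pi$ has finite dimension and splits according to the field content and the number of derivatives. On each piece, $S^s$ is the multiplication by $e^{s(d-\dim+O(\eps))}$. We let $\cB_\rel$ be the sum of the relevant pieces, and $\cB_\irr$ the sum of $\ker\pi$ and of the irrelevant pieces.
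\end{proof}

From now on $\tau$ is fixed, $\fp$ is the projection on $E$, and $|\cdot|$ is the maximum of the norms of the three components. Summing two geometric series gives the following fact. If a bounded sequence in $\cB_\rel\oplus\cB_\irr$ satisfies $n_{j+1}=An_j+w_j$ for $j\in\mathbf Z$, then
\begin{equation}\label{eq:hyp}
 \sup_j|n_j|\leq2\sup_j|w_j| .
\end{equation}
For sequences indexed by $\mathbf N$, the same holds with $\limsup$ in place of $\sup$.

The next lemma links the flow with the divergent diagrams.

\begin{lemma}\label{lem:flow}
There is a quadratic map $Q\colon\cB\to E$, bounded uniformly in $\eps$, such that for small $U$ and $s\in[\tau,3\tau]$,
\begin{equation}\label{eq:flow}
 \partial_s\,\fp\hat R^sU=\eps e\,\fp\hat R^sU+Q(\hat R^sU).
\end{equation}
For $g\in E$ we have $Q(g)=\frac12|S^{d-1}|\,\fp(g\star g)+O(\eps|g|^2)$.
\end{lemma}

\begin{proof}
Let $V_s$ be the sum over connected diagrams with vertices $\wick U$ and edges $C_s$, so that $R^s\wick U=S^sV_s$. We argue order by order, with labelled vertices and legs. The derivative in $s$ marks one edge, which then carries $\dot C_s$. Cutting the marked edge leaves either one connected diagram or two, with two more legs. Conversely, joining two legs gives a connected diagram with a marked edge, and each such diagram comes from two ordered pairs of legs. The signs agree by Wick's rule. Hence
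\[
 \partial_sV_s=\tfrac12\circlearrowleft_{\dot C_s}V_s+\tfrac12\,V_s\rightarrow_{\dot C_s}V_s,
\]
where $\circlearrowleft$ joins an ordered pair of legs of its argument, and $\rightarrow$ joins a leg of its first argument to a leg of the second.

Now $\hat R^sU=S^s\E_{P^{[e^s,\infty]}}V_s$ and $\partial_sP^{[e^s,\infty]}=-\dot C_s$. The term with $\circlearrowleft$ therefore cancels. Rescaling and applying $\fp$, we obtain \eqref{eq:flow} with
\[
 Q(U)=\tfrac12\,\fp\,\E_{P_+}\big(\wick U\rightarrow_{\dot C_0}\wick U\big).
\]
The operation $\rightarrow$ is bounded from $\cB_{h_0+1}\times\cB_{h_0+1}$ to $\cB_{h_0}$, by the argument of Lemma \ref{lem:tree} with one edge. Moreover $\E_{P_+}$ maps $\cB_{h_0}$ to $\cB_2$, on which $\fp$ is bounded. So $Q$ is bounded, and the integrated form of \eqref{eq:flow} extends to all small $U$ as in Remark \ref{rem:formal}.

For $g\in E$, Wick ordering removes the self-contractions. Thus $Q(g)$ is a sum over diagrams with two vertices, joined by edges $P_+$, one of which is marked. Since the model is admissible, $\fp$ keeps the diagrams whose legs form a marginal monomial, and it contracts them to a point. Fix such a diagram, and let $\Pi(x)$ be the product of the $P_+(x)$ over its edges. At $\eps=0$, the exponents $\Delta_a+\Delta_b$ of the edges add up to $2d-d=d$. The sum over the marked edge is then
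\[
 -\partial_s\big(e^{-ds}\Pi(e^{-s}x)\big)\big|_{s=0}=\operatorname{div}\big(x\,\Pi(x)\big).
\]
As $|x|\to\infty$, $|x|^d\Pi(x)$ tends to the product of the $M_{ab}$ over the edges. The integral in $x$ is therefore $|S^{d-1}|$ times this product. It depends smoothly on $\eps$, since the marked edge has Gaussian decay.
\end{proof}

\section{An exact beta function from the Polchinski flow}\label{sec:beta}

We prove Theorem \ref{thm:beta} in this section. We write $U=\eps v$ and $v=(g,r)$, with $g\in E$ and $r\in\cB_\rel\oplus\cB_\irr$, and we set $\sR^sv=\eps^{-1}\hat R^s(\eps v)$. By \eqref{eq:Rhat} and the Cauchy estimates, $\sR^s=S^s+O(\eps)$ in $C^3$ on bounded sets. In particular
\[
 \sR^\tau(g,r)=\big(g+\mu(g,r),\,Ar+\nu(g,r)\big),
\]
with $\mu$ and $\nu$ of order $\eps$ in $C^3$ on bounded sets. Equation \eqref{eq:flow} becomes
\begin{equation}\label{eq:flow2}
 \partial_s\,\fp\sR^sv=\eps\big(e\,\fp\sR^sv+Q(\sR^sv)\big).
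\end{equation}

\subsection{The invariant manifold}

\begin{proposition}\label{prop:manifold}
There is a map $\gamma\colon E\to\cB_\rel\oplus\cB_\irr$, of order $\eps$ in $C^1$, with the following property. Set $H(g)=(g,\gamma(g))$ and $\beta_\eps(g)=eg+Q(H(g))$. Then every solution $g\colon\R\to B_\rho$ of $\dot g=\eps\beta_\eps(g)$ satisfies $\sR^sH(g(t))=H(g(t+s))$ for $s\in[\tau,2\tau]$.
\end{proposition}

\begin{proof}
\emph{Step 1: a graph invariant under $\sR^\tau$.} Multiply $\mu$ and $\nu$ by a smooth compactly supported function of $g$ that equals $1$ on $B_{\rho+2}$. Consider the maps $\gamma$ for which $|\gamma|$, $|D\gamma|$ and the Lipschitz constant of $D\gamma$ are at most $C_1\eps$. This set is closed under uniform convergence. For such a $\gamma$, the map $\Theta(g)=g+\mu(g,\gamma(g))$ is a diffeomorphism of $E$, equal to the identity up to $O(\eps)$ in $C^{1,1}$. The invariance equation $\gamma\circ\Theta=A\gamma+\nu(\cdot,\gamma)$ reads
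\[
 \gamma_\irr=\big(A\gamma_\irr+\nu_\irr(\cdot,\gamma)\big)\circ\Theta^{-1},\qquad
 \gamma_\rel=A^{-1}\big(\gamma_\rel\circ\Theta-\nu_\rel(\cdot,\gamma)\big).
\]
For $C_1$ large and $\eps$ small, the right-hand side preserves our set. It contracts the uniform distance by a factor $\frac14+O(\eps)$. Let $\gamma$ be its fixed point.

Put $n(g,r)=r-\gamma(g)$. Subtracting the invariance equation from the formula for $\sR^\tau$, we get
\begin{equation}\label{eq:normal}
 n(\sR^\tau v)=An(v)+O(\eps|n(v)|)\qquad\text{for }g\in B_{\rho+2},\ |r|\leq1 .
\end{equation}

\emph{Step 2: the defect at intermediate scales.} The graph depends on the cut-off, and it need not be invariant under the other maps $\sR^s$. For $g\in B_{\rho+1}$ and $s\in[\tau,2\tau]$, set
\[
 \delta_s(g)=n(\sR^sH(g)),\qquad\delta(g)=\sup_{s\in[\tau,2\tau]}|\delta_s(g)| .
\]
The maps $\delta_s$ are uniformly bounded and Lipschitz. Since $\sR^s$ commutes with $\sR^\tau$, \eqref{eq:normal} gives
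\begin{equation}\label{eq:defect}
 \delta_s(\Theta g)=A\delta_s(g)+O(\eps|\delta_s(g)|).
\end{equation}
Let $\phi_s(g)=\fp\sR^sH(g)$, so that $\phi_\tau=\Theta$ and $\phi_{2\tau}=\Theta^2$. By \eqref{eq:flow2},
\[
 \partial_s\phi_s(g)=\eps\beta_\eps(\phi_s(g))+O(\eps\delta(g)).
\]
If $\Phi$ denotes the flow of $\eps\beta_\eps$, Gronwall's lemma yields
\begin{equation}\label{eq:gronwall}
 |\phi_s(g)-\Phi_{s-\tau}(\Theta g)|\leq C\eps\,\delta(g),\qquad s\in[\tau,2\tau].
\end{equation}

\emph{Step 3: the defect vanishes on complete orbits.} Let $g(t)$ be as in the statement. Set $k(t)=\Theta^{-1}g(t)$ and $\bar\delta=\sup_t\delta(k(t))<\infty$. Applying \eqref{eq:gronwall} at $k(t)$ with $s=2\tau$, we find $|\Theta g(t)-g(t+\tau)|\leq C\eps\bar\delta$. Since $\Theta^{-1}$ is $2$-Lipschitz and $g(t)=\Theta k(t)$, it follows that
\[
 |\Theta k(t)-k(t+\tau)|\leq2C\eps\bar\delta .
\]
Together with \eqref{eq:defect}, this gives $\delta_s(k(t+\tau))=A\delta_s(k(t))+O(\eps\bar\delta)$. By \eqref{eq:hyp} we have $\bar\delta\leq C'\eps\bar\delta$, hence $\bar\delta=0$. Therefore $k(t)=g(t-\tau)$, the point $\sR^sH(k(t))$ lies on the graph, and by \eqref{eq:gronwall} its first component is $g(t-\tau+s)$.
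\end{proof}

We set $V_g=\wick{\eps H(g)}$. Since $\gamma=O(\eps)$ in $C^1$, Lemma \ref{lem:flow} gives $\|\beta_\eps-\beta_0\|_{C^1(B_\rho)}=O(\eps)$. This proves the first part of Theorem \ref{thm:beta}. We next show that the attractors of $\beta_0$ are reached from local interactions.

\begin{proposition}\label{prop:basin}
Let $\Sigma_0$ be a compact, asymptotically stable invariant set of $\beta_0$, and let $\cO'\subset B_\rho$ be an open neighbourhood of it. Let $\Sigma_\eps$ be the union of the complete orbits of $\beta_\eps$ contained in $\cO'$. There is a neighbourhood $\cO$ of $\Sigma_0$ such that, for small $\eps$ and every $g\in\cO$, there is $r\in\cB_\rel$ for which the iterates of $(g,r)$ under $\sR^\tau$ converge to the set $H(\Sigma_\eps)$.
\end{proposition}

\begin{proof}
We first work with the cut-off maps $\mu$ and $\nu$. Given a sequence with $|r_j|\leq1$, define $g_0=g$ and $g_{j+1}=g_j+\mu(g_j,r_j)$, and consider the equations
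\[
 r_{j,\irr}=\sum_{0\leq i<j}A^{j-1-i}\nu_\irr(g_i,r_i),\qquad r_{j,\rel}=-\sum_{i\geq j}A^{j-1-i}\nu_\rel(g_i,r_i).
\]
The right-hand side is $O(\eps)$, and it is $O(\eps)$-Lipschitz for the norm $\sup_j2^{-j}|r_j|$. Its fixed point is an orbit of the cut-off map, with $r_0\in\cB_\rel$ and $r_j=O(\eps)$.

As long as $g_j$ stays in $B_\rho$, the cut-off plays no role. Integrating \eqref{eq:flow2} over $[\tau,2\tau]$, with $v=(g_{j-1},r_{j-1})$, we then get
\[
 g_{j+1}=g_j+\eps\tau\beta_0(g_j)+O(\eps^2),\qquad j\geq1,
\]
while $g_1=g+O(\eps)$. So the linear interpolation of the $g_j$, with time step $\eps\tau$, solves $\dot g=\beta_0(g)+O(\eps)$. An asymptotically stable compact set is stable under small persistent perturbations. Hence, if $\cO$ and $\eps$ are small, the $g_j$ stay in a fixed compact subset of $\cO'$.

By \eqref{eq:normal} and the one-sided form of \eqref{eq:hyp}, $n(g_j,r_j)\to0$. Consequently the set $\Omega$ of limit points of $(g_j)$ satisfies $\Theta\Omega=\Omega$. By \eqref{eq:defect} and \eqref{eq:hyp}, $\delta$ vanishes on $\Omega$, and by \eqref{eq:gronwall}, $\Theta=\Phi_\tau$ there. Every point of $\Omega$ thus lies on a complete orbit of $\beta_\eps$ that stays within $O(\eps)$ of $\Omega$. This gives $\Omega\subset\Sigma_\eps$.
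\end{proof}

\subsection{Schwinger functions}

Let $g(t)$ be a complete orbit in $B_\rho$, and write $g=g(0)$ and $V(t)=V_{g(t)}$. For an observable $F$, let $F(0)$ be its constant term and $F'=F-F(0)$. By Lemma \ref{lem:tree}, there is $\eta>0$, independent of $\eps$, such that for $V=\wick U$ with $|U|\leq\eta$ and $s\in[\tau,2\tau]$,
\begin{equation}\label{eq:contract}
 T_V^s1=1,\qquad\|T^s_VF\|_{h_0}\leq2\|F\|_{h_0},\qquad\|(T^s_VF)'\|_{h_0}\leq\tfrac12\|F'\|_{h_0}.
\end{equation}
For the last bound we used that the norm $\|\cdot\|_{4h_1}$ is at least four times $\|\cdot\|_{h_0}$ in positive degree. Hence the limit
\[
 \langle F\rangle_g=\lim_{j\to\infty}\big(T^\tau_{V((j-1)\tau)}\cdots T^\tau_{V(0)}F\big)(0)
\]
exists, with increments $O(2^{-j}\|F\|_{h_0})$. The $j$-th term is the normalised infinite-volume expectation of $F$, for the interaction $V(0)$ and the covariance $P^{[1,e^{j\tau}]}$. So $\langle\cdot\rangle_g$ is the expectation with ultraviolet cut-off $1$ and no infrared cut-off.

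This expectation is Euclidean invariant, since $T^s_V$ commutes with $O(d)$ and $T^s_V\mathsf t_y=\mathsf t_{e^{-s}y}T^s_V$. Using \eqref{eq:semigroup} to move $T^s$ past the maps $T^\tau$, and then \eqref{eq:contract}, we also get
\begin{equation}\label{eq:consistent}
 \langle F\rangle_{g(0)}=\langle T^s_{V(0)}F\rangle_{g(s)},\qquad s\in[\tau,2\tau].
\end{equation}

A \emph{source} is a finite sum $J=\sum_i\theta_if_i$, where the $\theta_i$ are Grassmann parameters and the $f_i$ are $\R^I$-valued Schwartz functions. We define the rescaled source $J^s$ by $J^s\cdot\psi=J\cdot\psi^s$.

\begin{proposition}\label{prop:schwinger}
The continuum limit
\[
 Z_g(J)=\lim_{t\to\infty}\big\langle e^{J^{-t}\cdot\psi}\big\rangle_{g(-t)}
\]
exists. Its coefficients are Euclidean invariant tempered distributions $G^g$. They are continuous in $g$, and $\mathcal D_sG^{g(0)}=G^{g(s)}$ for all $s\in\R$.
\end{proposition}

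\begin{proof}
For a covariance $C$, let $c_C(J)$ and $CJ$ be the quadratic form and the field in the shift formula
\[
 \int e^{J\cdot\zeta}F(\zeta)\,\dd\mu_C(\zeta)=e^{c_C(J)}\int F(\zeta+CJ)\,\dd\mu_C(\zeta).
\]
Both are linear in $C$. For $\ell\in[0,1]$ and $C=P^{[\ell,1]}$, set
\[
 F^\ell_{V,J}(\psi)=\exp\big(c_C(J)+J\cdot\psi+V(\psi+CJ)-V(\psi)\big).
\]
Since $\Delta_a+\Delta_b<d$, the field $CJ$ is a Schwartz function, which depends continuously on $\ell\in[0,1]$. As $V\in\cB_{h_0+1}$, it follows that $F^\ell_{V,J}$ is a polynomial in the $\theta_i$ with coefficients in $\cA_{h_0}$, and that these are continuous in $\ell$, $V$ and the $f_i$. The shift formula for $C_s$ and Remark \ref{rem:formal} give
\begin{equation}\label{eq:shift}
 T^s_VF^\ell_{V,J}=F^{\ell e^{-s}}_{R^sV,\,J^s}.
\end{equation}
Now $F^1_{V,J}=e^{J\cdot\psi}$. By \eqref{eq:consistent} and \eqref{eq:shift}, for $t\geq\tau$,
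\[
 \big\langle e^{J^{-t}\cdot\psi}\big\rangle_{g(-t)}=\big\langle F^{e^{-t}}_{V(0),J}\big\rangle_g\ \longrightarrow\ \big\langle F^0_{V(0),J}\big\rangle_g\qquad(t\to\infty).
\]
This proves existence, temperedness and invariance. Continuity in $g$ follows from the uniform convergence in the definition of $\langle\cdot\rangle_g$. Finally, replacing $t$ by $t+s$ in the definition of $Z$ gives $Z_{g(0)}(J)=Z_{g(s)}(J^s)$, which is the stated covariance.
\end{proof}

This completes the proof of Theorem \ref{thm:beta}. It remains to see that the Schwinger functions remember the couplings. Let $\mathcal S_0$ be the space of functions whose Fourier transform is in $C_c^\infty(\R^d\setminus\{0\})$. For $0<u<d$, the Fourier transform of $|x|^{-u}$ is $k_d(u)|p|^{u-d}$ with $k_d(u)>0$. So $P$ is invertible on $\mathcal S_0$ for small $\eps$ if the matrix
\[
 \hat M_{ab}=k_d(\Delta_a^0+\Delta_b^0)\,M_{ab}
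\]
is invertible.

\begin{lemma}\label{lem:first}
For sources with $f_i\in\mathcal S_0$,
\begin{equation}\label{eq:first}
 \log Z_g(J)=c_P(J)+\eps\int g(PJ)\,\dd y+O(\eps^2).
\end{equation}
The error is also $O(\eps^2)$-Lipschitz in $g$, and both bounds are uniform for $f_i$ in bounded sets of the Schwartz space. If $\hat M$ is invertible and $\eps$ is small, then $g\mapsto G^g$ is injective.
\end{lemma}

\begin{proof}
For any sequence with $|U_i|\leq\eta$, put $V_i=\wick{U_i}$. Let $Z_j(U_0,\dots,U_j)$ be the $j$-th increment of the sequence $(T^\tau_{V_{j-1}}\cdots T^\tau_{V_0}F^0_{V_0,J})(0)$. By \eqref{eq:contract}, $Z_j$ is analytic and $O(2^{-j})$. We have $Z_g(J)=\sum_jZ_j$, evaluated at $U_i=\eps H(\Theta^ig)$.

These $U_i$ are $O(\eps)$, and they are $O(\eps e^{C\eps i})$-Lipschitz in $g$. The difference $U_i-\eps S^{i\tau}g$ is $O(\eps^2(i+1)e^{C\eps i})$, in size and in Lipschitz norm. The Cauchy estimates for $Z_j$ therefore give
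\[
 Z_g(J)=e^{c_P(J)}+\eps\sum_jDZ_j(0)\big[(S^{i\tau}g)_{i\leq j}\big]+O(\eps^2),
\]
with the same bound on the Lipschitz constant of the error.

The sequence $(S^{i\tau}g)_i$ is the derivative at $\lambda=0$ of the orbit of $\lambda g$ under $\hat R^\tau$. So \eqref{eq:shift} computes the partial sums of the series. With $L=e^{j\tau}$, they equal
\[
 e^{c_{P^{[0,L]}}(J)}\int\big(\E_{-P^{[L,\infty]}}\,g\big)\big(P^{[0,L]}J\big)\,\dd y .
\]
As $L\to\infty$, $P^{[L,\infty]}(0)\to0$ and $P^{[0,L]}J\to PJ$ in the Schwartz space. This proves \eqref{eq:first}.

Suppose that $\hat M$ is invertible, and let $\psi_{a_1}\cdots\psi_{a_k}$ be a marginal monomial. Then $k$ is even, and $k\geq4$ since $\Delta^0_a<d/2$. Fix a real non-zero $\chi\in\mathcal S_0$. Choose $J$ such that $(PJ)_{a_i}=\theta_i\chi$ for $i\leq k$, and such that the other components of $PJ$ vanish. The coefficient of $\theta_1\cdots\theta_k$ in \eqref{eq:first} is then $\eps\int\chi^k$ times the coefficient of the monomial in $g$, up to the error. Hence $G^g=G^{g'}$ implies $\eps|g-g'|\leq C\eps^2|g-g'|$, and so $g=g'$.
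\end{proof}

\section{Universality proof}\label{sec:univ}

We now choose the model. Section \ref{sec:blocks} computes the product $\star$ on two families of monomials. Section \ref{sec:model} assembles them into a model whose vector field $\beta_0$ has many free parameters. In Section \ref{sec:approx} we show that these vector fields contain every flow, and we conclude in Section \ref{sec:end}.

\subsection{Two building blocks}\label{sec:blocks}

The product $\star$ is commutative on even elements. If $M$ is block diagonal, it factorises over the blocks, for products of even monomials.

\begin{example}
We have $(\psi_1\psi_2)\star(\psi_1\psi_2)=-2M_{12}\psi_1\psi_2-M_{12}^2$. More generally, let $O$ be a product of $2k$ distinct fields. A term of $O\star O$ proportional to $O$ contracts exactly one copy of each field. It is thus given by a perfect matching of the fields of $O$, together with an orientation of each pair. For a fixed matching, we write $O$ as a signed product of $k$ commuting pairs and apply the previous formula to each pair. Summing over the matchings, we find that
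\begin{equation}\label{eq:pf}
 \text{the coefficient of $O$ in $O\star O$ is }(-2)^k\Pf(M|_O).
\end{equation}
\end{example}

The first block decides which coupling acts on which. Let $n\geq2$. The fields are $c_1,\dots,c_{n-1}$, a field $w_{ij}=w_{ji}$ for each pair $0\leq i<j\leq n$, and $y_1,\dots,y_n$. For $1\leq j\leq n$ we set, with a fixed order of the factors,
\[
 L_j=c_1\cdots c_{n-1}\;y_j\prod_{0\leq i\leq n,\ i\neq j}w_{ij}.
\]
This monomial has degree $2n$, and it is the only one of the family that contains $y_j$.

\begin{lemma}\label{lem:block1}
For every real matrix $(a_{ij})_{1\leq i,j\leq n}$, one can choose $M$ on this block so that the component of $L_i\star L_j$ along $L_1,\dots,L_n$ is $a_{ij}L_i+a_{ji}L_j$ if $i\neq j$, and $a_{ii}L_i$ if $i=j$.
\end{lemma}

\begin{proof}
Attach distinct positive numbers $t_w$ to the fields $w=w_{ij}$, and set $M(c_l,w)=t_w^{\,l}$. Let $x_{ij}=M(w_{ij},y_j)$, for $j\geq1$ and $i\neq j$, be free parameters. All the entries not determined by these and by antisymmetry are zero.

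Only $L_i$ and $L_j$ can occur in $L_i\star L_j$, because of the fields $y$. Let $i\neq j$, and consider a term proportional to $L_i$. It has $n$ contractions. The $n$ uncontracted fields of $L_j$ must belong to $L_i$, so they are $c_1,\dots,c_{n-1},w_{ij}$. The copies of these fields in $L_i$ are then contracted with the other $n$ fields of $L_j$. The field $y_j$ can only be contracted with $w_{ij}$. The fields $c_l$ are contracted with the $w_{kj}$, $k\neq i,j$, which gives a non-zero Vandermonde determinant. The coefficient is therefore a non-zero multiple of $x_{ij}$, and we choose $x_{ij}$ to make it equal to $a_{ij}$.

By \eqref{eq:pf}, the coefficient of $L_j$ in $L_j\star L_j$ is $(-2)^n\Pf(M|_{L_j})$. Expanding along $y_j$, this is a linear combination of the $x_{ij}$, $i\neq j$, whose coefficients are again non-zero. The parameter $x_{0j}$ has not been used yet, and we choose it to obtain $a_{jj}$.
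\end{proof}

The second block provides a non-linearity. Its fields are $z_1,z_2,z_3,z_4$, with
\[
 M_{13}=M_{14}=M_{24}=1,\qquad M_{23}=-1,\qquad M_{12}=M_{34}=0 .
\]
For $\xi\in\R^2$ we set
\[
 Y=z_1z_2z_3z_4,\qquad X_\xi=(\xi_1z_1+\xi_2z_2)z_3,\qquad\alpha(\xi)=\xi_1-\xi_2,\qquad B=\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]

\begin{lemma}\label{lem:block2}
The components of $Y\star Y$ and $X_\xi\star Y$ along $Y$ are $-8Y$ and $-2\alpha(\xi)Y$. The components of $X_\xi\star Y$ and $X_\xi\star X_\xi$ along $z_1z_3,z_2z_3$ are $\pm X_{B\xi}$ and $-2\alpha(\xi)X_\xi$, with a sign independent of $\xi$.
\end{lemma}

\begin{proof}
The first value follows from \eqref{eq:pf} and $\Pf(M)=-2$. The second and the fourth involve a single contraction with $X_\xi$, which acts as the derivation
\[
 -(\xi_1z_1+\xi_2z_2)(\partial_1-\partial_2)-z_3\big(\alpha(\xi)\partial_3+(\xi_1+\xi_2)\partial_4\big).
\]
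This derivation multiplies both $Y$ and $X_\xi$ by $-2\alpha(\xi)$. In the third case, both fields of $X_\xi$ are contracted. The first is contracted with $z_4$, which gives $\xi_1+\xi_2$. The second is contracted with $z_1z_2$, which leaves $-(\partial_1-\partial_2)(z_1z_2)=-(z_1+z_2)$.
\end{proof}

\subsection{The model}\label{sec:model}

Let $m,q\geq1$ and $\omega>0$, and let $b\in\R^{m\times q}$ and $\lambda_1,\dots,\lambda_q\in\R^{m+1}$. With $D=\operatorname{diag}(1,-1)$, we consider the following system for $u=(u_0,\dots,u_m)$ and $\xi_1,\dots,\xi_q\in\R^2$:
\begin{equation}\label{eq:system}
\begin{aligned}
 \dot u_0&=\omega u_0(1-u_0),\\
 \dot u_i&=u_i\sum_{k=1}^qb_{ik}\,\alpha(\xi_k),&&1\leq i\leq m,\\
 \dot\xi_k&=\omega\big(D+(\lambda_k\cdot u)B-\alpha(\xi_k)\big)\xi_k,&&1\leq k\leq q .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:model}
There is an admissible model, with $|I|$ even, whose vector field $\beta_0$ is \eqref{eq:system}.
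\end{proposition}

\begin{proof}
We take the first block with $n=m+1+q$, and $q$ copies of the second block, with fields $z_{k,l}$ and monomials $Y_k$, $X_{k,\xi}$. We add three or four \emph{extra fields}, on which $M$ vanishes, so that $|I|$ is even. The matrix $M$ is block diagonal. We rename $L_1,\dots,L_n$ as $L(u_0),\dots,L(u_m),L(\xi_1),\dots,L(\xi_q)$, and we set
\[
 O_i=L(u_i)\,Y_1\cdots Y_q,\qquad O_{k,\xi}=L(\xi_k)\,X_{k,\xi}\prod_{l\neq k}Y_l .
\]

\emph{Dimensions.} We give a free dimension to each field other than the $y_j$, except that $z_{k,1}$ and $z_{k,2}$ share one. We take the free dimensions close to $d/(2n+4q)$ and such that, together with $1$, they are linearly independent over $\mathbf Q$. The dimension of $y_j$ is fixed by requiring that the corresponding $O_i$ or $O_{k,\xi}$ has dimension $d$. It is close to $d/(2n+4q)$ or to three times this number. All the dimensions thus lie in $(0,d/2)$.

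Consider a non-zero marginal monomial with $p$ derivatives, containing $y_j$ with multiplicity $p_j$. Linear independence gives two conclusions. First, $d\sum_jp_j+p=d$. Second, the multiplicity of each free dimension is $\sum_jp_j$ times its multiplicity in the operator containing $y_j$, the sum being taken term by term. If all the $p_j$ vanish, the monomial has no field, which is excluded. So $p=0$, and exactly one $p_j$ is non-zero and equal to $1$. Since $z_{k,1}^2=z_{k,2}^2=0$, the monomial is, up to a sign, some $O_i$ or some $O_{k,\xi}$ with $\xi$ a basis vector. The model is therefore admissible, and the elements of $E$ are
\[
 g=\sum_{i=0}^mu_iO_i+\sum_{k=1}^qO_{k,\xi_k}.
\]

\emph{Linear part.} We take $e_a=\omega$ for the fields $z_{k,1}$ and for the field $y$ of $L(u_0)$. We take $e_a=-\omega$ for the fields $z_{k,2}$, and $e_a=0$ otherwise. This gives the linear terms of \eqref{eq:system}.

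\emph{Quadratic part.} We factorise $\star$ over the blocks and apply Lemmas \ref{lem:block1} and \ref{lem:block2}. The $u_i$ component of $\fp(g\star g)$ is a linear combination of the terms $u_ju_i$ and $\alpha(\xi_k)u_i$. The $\xi_k$ component is a linear combination of $u_jB\xi_k$, of $\alpha(\xi_k)\xi_k$, and of $\alpha(\xi_l)B\xi_k$ for $l\neq k$. Each of these $n^2$ terms is multiplied by a non-zero constant and by its own entry of the matrix $(a_{ij})$. These entries are arbitrary, so we can match \eqref{eq:system}.
\end{proof}

\subsection{Approximation of flows}\label{sec:approx}

A closed invariant $C^1$ submanifold of a vector field on a Euclidean space is \emph{normally attracting} if the linearised flow contracts its normal bundle exponentially, and exponentially faster than it contracts any tangent vector. We use two classical theorems.

\begin{itemize}
\item \emph{Persistence} \cite{Fen71}, \cite[Thm.~4.1]{HPS77}. A normally attracting manifold of a $C^1$ vector field is asymptotically stable. It has a neighbourhood $\cO'$ such that every vector field close enough in $C^1$ has a normally attracting manifold containing all its complete orbits in $\cO'$. This manifold converges in $C^1$ to the original one as the perturbation tends to zero.
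\item \emph{Slow manifolds} \cite{Fen79}. Consider a smooth system $\dot u=F_1(u,v)$, $\dot v=\omega F_2(u,v)$. Suppose that $F_2(u,v_\infty(u))=0$ for $u$ near a compact box, and that the eigenvalues of $\partial_vF_2$ at these points have negative real parts. Then, for large $\omega$, there is a locally invariant graph $v=v_\omega(u)$ over the box, and $v_\omega\to v_\infty$ in $C^1$. The linearised flow contracts the directions normal to this graph at a rate at least $c\omega$.
\end{itemize}

\begin{proposition}\label{prop:approx}
Let $\Sigma$, $f$ and $\cU$ be as in Theorem \ref{thm:main}, with $\cU$ open. One can choose the parameters so that \eqref{eq:system} has a normally attracting manifold $\Sigma_0$ with the following property. There is a smooth map $\varpi$ from a neighbourhood of $\Sigma_0$ to $\Sigma$, which restricts to a diffeomorphism on $\Sigma_0$ and sends the vector field on $\Sigma_0$ to an element of $\cU$.
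\end{proposition}

\begin{proof}
We may assume that $f$ is smooth. Embed $\Sigma$ in the interior of a compact box $\mathcal K\subset(0,\infty)^m$, and let $\varpi$ be the retraction of a tubular neighbourhood. Extend $f$ to a smooth field $\tilde f$ on $\mathcal K$, with a contraction along the fibres of $\varpi$ so strong that $\Sigma$ is normally attracting.

Let $\sigma(t)=t+\sqrt{1+t^2}$. The span of the functions $\sigma(\lambda_0+\sum_{j\geq1}\lambda_ju_j)$ is dense in $C^1(\mathcal K)$. Indeed, its closure contains their derivatives in $\lambda_1,\dots,\lambda_m$ at $0$, which are the monomials of each degree $p$ multiplied by $\sigma^{(p)}(\lambda_0)$. Since $\sigma$ is not a polynomial, this factor is non-zero for some $\lambda_0$. Applying this to the functions $\tilde f_i/u_i$, we find $q$, $b$ and $\lambda_1,\dots,\lambda_q$ such that
\begin{equation}\label{eq:reduced}
 \dot u_i=u_i\sum_kb_{ik}\,\sigma(\lambda_k\cdot u),\qquad u_0=1,
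\end{equation}
is as close to $\tilde f$ in $C^1(\mathcal K)$ as we wish.

In \eqref{eq:system}, the fast variables are $u_0$ and the $\xi_k$. The matrix $D+tB$ has eigenvalues $t\pm\sqrt{1+t^2}$. Using $\sigma^2-2t\sigma=1$, one checks that
\[
 \xi(t)=\tfrac12\sigma(t)\big(\sigma(t)+1,\ \sigma(t)-1\big)
\]
is an eigenvector for the eigenvalue $\sigma(t)$, and that $\alpha(\xi(t))=\sigma(t)$. So $u_0=1$, $\xi_k=\xi(\lambda_k\cdot u)$ is an equilibrium of the fast equations. Their linearisation there is block triangular. After division by $\omega$, its eigenvalues are $-1$ and, for $t=\lambda_k\cdot u$, the numbers $-\sigma(t)$ and $-2\sqrt{1+t^2}$. All of them are negative.

For large $\omega$ we thus obtain a slow manifold, on which the vector field is $C^1$-close to \eqref{eq:reduced}. By persistence, it contains a manifold $\Sigma_0$ that is normally attracting within the slow manifold. The remaining directions contract at a rate at least $c\omega$, so $\Sigma_0$ is normally attracting in $E$.

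We regard $\varpi$ as a function on $E$ that depends only on $(u_1,\dots,u_m)$. It restricts to a diffeomorphism on $\Sigma_0$, whose inverse $\iota$ is $C^1$-close to $x\mapsto(1,x,(\xi(\lambda_k\cdot(1,x)))_k)$. The induced vector field is $(D\varpi\,\beta_0)\circ\iota$. It involves only the equations for $u_1,\dots,u_m$, which do not contain $\omega$. It is therefore $C^1$-close to $f$.
\end{proof}

\subsection{Conclusion of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\cU$ is open. Take the parameters given by Proposition \ref{prop:approx} and the model given by Proposition \ref{prop:model}. We perturb $M$ slightly so that the following holds:
\begin{equation}\label{eq:generic}
\begin{gathered}
 \hat M\text{ is invertible, its off-diagonal entries are non-zero, and so are}\\
 \text{its $2\times2$ minors with disjoint sets of rows and columns.}
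\end{gathered}
\end{equation}
This is possible because $|I|$ is even, so that each condition is the non-vanishing of a non-zero polynomial. The space $E$ does not change, and $\beta_0$ changes little in $C^1$ on bounded sets. By persistence, the conclusion of Proposition \ref{prop:approx} still holds.

Let $\cO'$ be a bounded neighbourhood of $\Sigma_0$ as in the persistence theorem, and take $\rho$ with $\cO'\subset B_\rho$. By Theorem \ref{thm:beta}, for small $\eps$ the complete orbits of $\beta_\eps$ in $\cO'$ form a manifold $\Sigma_\eps$ that is $C^1$-close to $\Sigma_0$. Let $\iota_\eps\colon\Sigma\to\Sigma_\eps$ be the inverse of $\varpi$. The vector field $f_\eps=(D\varpi\,\beta_\eps)\circ\iota_\eps$ belongs to $\cU$ for small $\eps$, and $\iota_\eps$ conjugates its flow to that of $\beta_\eps$ on $\Sigma_\eps$.

We set $V^x=V_{\iota_\eps(x)}$ and $G^x=G^{\iota_\eps(x)}$. Then (i) follows from Theorem \ref{thm:beta}, (ii) from Proposition \ref{prop:schwinger} and Lemma \ref{lem:first}, and (iii) from Proposition \ref{prop:basin}.
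\end{proof}

For the corollary we need to know that the free covariance has no continuous linear symmetry.

\begin{lemma}\label{lem:rigid}
In the model above, at $\eps=0$, the only constant matrix $W$ with $WP+PW^{\mathsf T}=0$ is $W=0$.
\end{lemma}

\begin{proof}
Let $b$ be an extra field and $a\neq b$. In Fourier space, the $(a,b)$ entry of the equation reads, for all $t>0$,
\[
 \sum_cW_{ac}\hat M_{cb}\,t^{\Delta_c+\Delta_b}+\sum_c\hat M_{ac}W_{bc}\,t^{\Delta_a+\Delta_c}=0 .
\]
The dimension $\Delta_b$ is rationally independent of the others. The exponents that contain it come from the first sum and from the term $c=b$ of the second. Hence, for every class $\mathcal C$ of fields of equal dimension,
\[
 \sum_{c\in\mathcal C}\big(W_{ac}+W_{bb}\,\delta_{ac}\big)\hat M_{cb}=0 .
\]
The classes are the singletons and the pairs $\{z_{k,1},z_{k,2}\}$. Taking for $a$ another extra field and $\mathcal C=\{a\}$, we get $W_{aa}+W_{bb}=0$. There are at least three extra fields, so $W_{bb}=0$ for each of them.

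Now fix any $a$. If $\mathcal C=\{c\}$, we choose an extra field $b\neq a,c$ and obtain $W_{ac}=0$. If $\mathcal C$ is a pair, we choose two extra fields different from $a$, and we conclude with \eqref{eq:generic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (b), let $f$ generate the geodesic flow of a closed hyperbolic surface. Anosov flows are structurally stable \cite[Ch.~18]{KH95}. So we can choose $\cU$ such that all its elements generate Anosov flows that are orbit equivalent to that of $f$, and hence transitive. By (ii), the map $x\mapsto G^x$ is a homeomorphism onto its image, and it conjugates such a flow to the action of dilations.

For (a), let $\Sigma$ be the circle and $\cU$ the set of vector fields with no zero. The flow of $f_\eps$ is periodic, and the first claim follows from (ii). Let $g(s)$ be the corresponding orbit in $E$. Suppose that $G^{g(s)}$ is obtained from $G^{g(0)}$ by a continuous family of changes of fields $\Lambda_s$, with $\Lambda_0=1$.

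By Lemma \ref{lem:rigid}, there are finitely many pairs of test functions in $\mathcal S_0$ such that the map $\Lambda\mapsto\Lambda P\Lambda^{\mathsf T}$, tested on them, has an injective differential at $\Lambda=1$. This holds uniformly for small $\eps$. By \eqref{eq:first}, the two-point functions of all the $G^{g(s)}$ equal $P+O(\eps)$ on these pairs. There is therefore a constant $c>0$, independent of $\eps$, such that $|\Lambda_s-1|\leq c$ implies $|\Lambda_s-1|=O(\eps)$. By continuity, $\Lambda_s=1+O(\eps)$ for all $s$.

We now test \eqref{eq:first} on the sources used at the end of the proof of Lemma \ref{lem:first}. The connected functions of order at least four are $O(\eps)$, so $\Lambda_s$ changes them by $O(\eps^2)$. This gives $|g(s)-g(0)|=O(\eps)$ for all $s$. But $g(s)$ runs through $\Sigma_\eps$, whose diameter is bounded below. This is a contradiction for small $\eps$.
\end{proof}

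\begin{thebibliography}{GMRS24}\small

\bibitem[AR98]{AR98} A.~Abdesselam, V.~Rivasseau. \emph{Explicit fermionic tree expansions.} Lett. Math. Phys. \textbf{44} (1998), 77--88.

\bibitem[BJP22]{BJP22} M.~M.~Bosschaert, C.~B.~Jepsen, F.~K.~Popov. \emph{Chaotic RG flow in tensor models.} Phys. Rev. D \textbf{105} (2022), 065021.

\bibitem[BLM26]{BLM26} Y.~Bruned, P.~Laubie, A.~Minguella. \emph{On the equivalence between the Polchinski flow and the Connes-Kreimer approaches to perturbative renormalisation.} arXiv preprint, August 2026.

\bibitem[CK00]{CK00} A.~Connes, D.~Kreimer. \emph{Renormalization in quantum field theory and the Riemann--Hilbert problem I.} Comm. Math. Phys. \textbf{210} (2000), 249--273.

\bibitem[DEE83]{DEE83} B.~Derrida, J.-P.~Eckmann, A.~Erzan. \emph{Renormalisation groups with periodic and aperiodic orbits.} J. Phys. A \textbf{16} (1983), 893--906.

\bibitem[Fen71]{Fen71} N.~Fenichel. \emph{Persistence and smoothness of invariant manifolds for flows.} Indiana Univ. Math. J. \textbf{21} (1971), 193--226.

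\bibitem[Fen79]{Fen79} N.~Fenichel. \emph{Geometric singular perturbation theory for ordinary differential equations.} J. Differential Equations \textbf{31} (1979), 53--98.

\bibitem[FGS13]{FGS13} J.-F.~Fortin, B.~Grinstein, A.~Stergiou. \emph{Limit cycles and conformal invariance.} JHEP \textbf{01} (2013), 184.

\bibitem[GK85]{GK85} K.~Gaw\k{e}dzki, A.~Kupiainen. \emph{Renormalization of a non-renormalizable quantum field theory.} Nucl. Phys. B \textbf{262} (1985), 33--48.

\bibitem[GMR21]{GMR21} A.~Giuliani, V.~Mastropietro, S.~Rychkov. \emph{Gentle introduction to rigorous Renormalization Group: a worked fermionic example.} JHEP \textbf{01} (2021), 026. arXiv:2008.04361.

\bibitem[GMRS24]{GMRS24} A.~Giuliani, V.~Mastropietro, S.~Rychkov, G.~Scola. \emph{Non-trivial fixed point of a $\psi^4_d$ fermionic theory, II. Anomalous exponent and scaling operators.} arXiv:2404.14904.

\bibitem[GW02]{GW02} S.~D.~G{\l}azek, K.~G.~Wilson. \emph{Limit cycles in quantum theories.} Phys. Rev. Lett. \textbf{89} (2002), 230401.

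\bibitem[HPS77]{HPS77} M.~W.~Hirsch, C.~C.~Pugh, M.~Shub. \emph{Invariant Manifolds.} Lecture Notes in Math. \textbf{583}, Springer, 1977.

\bibitem[JKP21]{JKP21} C.~B.~Jepsen, I.~R.~Klebanov, F.~K.~Popov. \emph{RG limit cycles and unconventional fixed points in perturbative QFT.} Phys. Rev. D \textbf{103} (2021), 046015.

\bibitem[KH95]{KH95} A.~Katok, B.~Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems.} Cambridge University Press, 1995.

\bibitem[LPR13]{LPR13} M.~A.~Luty, J.~Polchinski, R.~Rattazzi. \emph{The $a$-theorem and the asymptotics of 4D quantum field theory.} JHEP \textbf{01} (2013), 152.

\bibitem[LRS03]{LRS03} A.~LeClair, J.~M.~Rom\'an, G.~Sierra. \emph{Russian doll renormalization group and Kosterlitz--Thouless flows.} Nucl. Phys. B \textbf{675} (2003), 584--606.

\bibitem[MBK82]{MBK82} S.~R.~McKay, A.~N.~Berker, S.~Kirkpatrick. \emph{Spin-glass behavior in frustrated Ising models with chaotic renormalization-group trajectories.} Phys. Rev. Lett. \textbf{48} (1982), 767--770.

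\bibitem[MN03]{MN03} A.~Morozov, A.~J.~Niemi. \emph{Can renormalization group flow end in a Big Mess?} Nucl. Phys. B \textbf{666} (2003), 311--336.

\bibitem[P84]{P84} J.~Polchinski. \emph{Renormalization and effective lagrangians.} Nucl. Phys. B \textbf{231} (1984), 269--295.

\bibitem[Pas26]{Pas26} P.~R.~Pasnoori. \emph{RG limit cycles in BKT flows $\equiv$ periodic real-time dynamics in the current-current perturbed $SU(2)_1$ WZW model.} arXiv:2609.34248.

\bibitem[Pin99]{Pin99} A.~Pinkus. \emph{Approximation theory of the MLP model in neural networks.} Acta Numerica \textbf{8} (1999), 143--195.

\bibitem[Tao18]{Tao18} T.~Tao. \emph{On the universality of the incompressible Euler equation on compact manifolds.} Discrete Contin. Dyn. Syst. \textbf{38} (2018), 1553--1565.

\bibitem[TdL22]{TdL22} F.~Torres de Lizaur. \emph{Chaos in the incompressible Euler equation on manifolds of high dimension.} Invent. Math. \textbf{228} (2022), 687--715.

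\bibitem[Wie88]{Wie88} C.~Wieczerkowski. \emph{Symanzik's improved actions from the viewpoint of the renormalization group.} Comm. Math. Phys. \textbf{120} (1988), 149--176.

\bibitem[Wil71]{Wil71} K.~G.~Wilson. \emph{Renormalization group and strong interactions.} Phys. Rev. D \textbf{3} (1971), 1818--1846.

\bibitem[WK74]{WK74} K.~G.~Wilson, J.~Kogut. \emph{The renormalization group and the $\epsilon$ expansion.} Phys. Rep. \textbf{12} (1974), 75--199.

\bibitem[WOC22]{WOC22} J.~D.~Watson, E.~Onorati, T.~S.~Cubitt. \emph{Uncomputably complex renormalisation group flows.} Nat. Commun. \textbf{13} (2022), 7618.

\bibitem[Zam86]{Zam86} A.~B.~Zamolodchikov. \emph{``Irreversibility'' of the flux of the renormalization group in a 2D field theory.} JETP Lett. \textbf{43} (1986), 730--732.

\end{thebibliography}
\end{document}
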